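\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{thm}{subsection}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\p{\partial}
\def\Ha{\mathcal{H}^2}
\def\M{\mathcal{M}}

\begin{document}
\title{A smooth Jordan curve that bounds no soap film of least area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The general problem of Plateau asks for the smallest of all soap films that a given wire can hold. The standard model of a soap film is an $(\mathbf M,0,\delta)$-minimal set in the sense of Almgren, with $\delta>0$ arbitrary. Minimizers have been found in many classes defined by a topological spanning condition, but it has remained open whether a smooth Jordan curve bounds a film of least area among all films. We show that it need not. Every smooth Jordan curve in $\R^3$ can be changed in an arbitrarily small ball, keeping its knot type, into a $C^\infty$ curve for which the infimum of the areas of soap films is positive and is not attained. The infimum is approached by films that are stable under all small deformations, so there is no smallest stable film either. The same curve bounds a unique stationary integral varifold of least area, and this varifold is not a soap film.
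\end{abstract}

\section{Introduction}

In the form closest to the experiments, Plateau's problem asks for the smallest soap film on a given wire. Almgren \cite{Alm76} modeled a soap film as a set whose area cannot be reduced by a Lipschitz deformation that has diameter less than some $\delta>0$ and avoids the wire. Taylor \cite{Tay76} proved that such sets have exactly the interior singularities that Plateau observed. For a smoothly embedded closed curve $\G\subset\R^3$ there are three basic questions:
\begin{enumerate}
\item Does $\G$ bound a soap film?
\item Is the infimum of the areas of all soap films bounded by $\G$ positive?
\item Is this infimum attained?
\end{enumerate}

The answer to (1) is yes, by work going back to Reifenberg \cite{Rei60}. The answer to (2) is yes, by Allard's monotonicity formulas \cite{All72,All75}. Question (3) is harder because $\delta$ may tend to zero along a minimizing sequence. Morgan \cite{Mor88} pointed out this lack of compactness, and Harrison and Pugh record (3) as an open problem in \cite[\S5]{HP16b}.

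Previous work either shrinks or enlarges the class of competitors. Harrison \cite{Har14}, aiming at a class that contains all films seen in nature, minimized area among surfaces that meet every simple link of $\G$. Minimizers for spanning conditions of this kind were shown to exist and to be soap films in \cite{HP16a,DGM17}. Related results hold for homological conditions \cite{Fan16}, for covering spaces \cite{Bra95}, and for certain sliding classes \cite{DL25}. The closest result to (3) is due to Tissot \cite{Tis26}, who finds a smallest $(\mathbf M,0,\infty)$-minimal set among those that span $\G$ modulo some proper normal subgroup of the knot group. A spanning condition can leave films out. Some films retract onto the wire, and some touch only part of it \cite{Par92,Bra95,DW98}. In the other direction, Almgren \cite{Alm66} minimized among stationary varifolds. That class is compact and contains all soap films, but it contains other things as well.

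In this paper we answer (3) in the negative. We first state the result roughly.

\begin{thm}\label{rough}
There is a $C^\infty$ Jordan curve in $\R^3$, of any prescribed knot type, that bounds no soap film of least area.
\end{thm}

See Theorem \ref{main} for the precise statement. As in Almgren's definition, films need not touch the whole wire, and deformations must avoid the wire but may surround it. Variants of the definition are discussed in Remarks \ref{end}.

The example is a closed bubble $V$ stretched over finitely many arcs of the wire, which we call ribs. It is minimal between the ribs and has a shallow crease along each of them. The creases fade to infinite order at the tips of the ribs. Beyond each tip the wire carries a sequence of tiny bumps that accumulate at the tip. The bubble can be peeled off a rib in any neighborhood of the tip, so it is not a soap film. A nearby surface that stays attached to the wire a little past the tips is a stable film, and there is a sequence of these converging to $V$.

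The main work is to show that no stationary varifold does better than $V$. A competitor can gain area by peeling off part of a rib, but it can be in equilibrium only if the bumps hold it up. We show that this costs more than the peeling gains. The tool that reduces arbitrary varifolds to surfaces is a regularity theorem near shallow creases, Theorem \ref{shallow}. Its proof uses the extended monotonicity formula of Gromov and of Ekholm, White and Wienholtz \cite{EWW02}, in the way David \cite{Dav16} used it to identify truncated $Y$-sets among sliding minimal sets. Our proof of stability is a mod $2$ version of the paired calibrations of Lawlor and Morgan \cite{LM94}.

\section{Soap films and stationary varifolds}

\subsection{Soap films}

Smooth means $C^\infty$. Let $\G\subset\R^3$ be a smooth Jordan curve. For a Lipschitz map $\phi:\R^3\to\R^3$ put $U_\phi=\{p:\phi(p)\ne p\}$. We call $\phi$ a \emph{$\delta$-deformation} if the closure of $U_\phi\cup\phi(U_\phi)$ has diameter less than $\delta$ and is disjoint from $\G$.

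\begin{defn}\label{film}
Let $S\subset\R^3\setminus\G$ be nonempty and bounded, with $\Ha(S)<\infty$ and $S=\operatorname{spt}(\Ha\lfloor_S)\setminus\G$. We call $S$ a \emph{\textbf{soap film}} bounded by $\G$ if it is $(\mathbf M,0,\delta)$-minimal for some $\delta>0$, that is,
\[
\Ha(S\cap U_\phi)\le \Ha(\phi(S\cap U_\phi))\quad\text{for every $\delta$-deformation }\phi.
\]
We call $S$ \emph{\textbf{stable}} if there is $\delta>0$ such that $\Ha(S)\le\Ha(\phi(S))$ for every Lipschitz $\phi$ with $\sup|\phi-\mathrm{id}|<\delta$ and $\phi(\overline S\cap\G)\subset\G$.
\end{defn}

A stable set is a soap film. The maps in the definition of stability may move the whole film, slide it along the wire, and push it across the wire.

\subsection{Varifolds with boundary}

A \emph{$\G$-stationary varifold} is an integral $2$-varifold $W$ of locally finite mass in $\R^3$ that is stationary in $\R^3\setminus\G$. Here $\G$ may also be a line. We write $|W|$ for its support and $A(W)$ for its mass. A soap film is rectifiable \cite[II.3]{Alm76}, and so defines a $\G$-stationary varifold of multiplicity one. We use the following standard facts.

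\begin{description}
\item[(V1)] At points of $|W|\setminus\G$ the density is at least $1$. Where it is less than $3/2$, $W$ is a smooth surface of multiplicity one. Off $\G$, convergence to a smooth surface of multiplicity one is smooth convergence \cite{All72,AA76}. Off $\G$, the set $|W|$ cannot touch a strictly mean convex $C^2$ surface from the inside, and if it touches a minimal surface from one side then it contains that surface locally \cite{SW89}.

\item[(V2)] The first variation of $W$ is a measure on $\G$, normal to $\G$. For $p\in\G\cap|W|$ the ratio $e^{Cr}\|W\|(B_r(p))/\pi r^2$ is nondecreasing for $r<1/C$, and its limit at $0$ is at least $1/2$. The constant $C$ depends only on $\G$ and scales like curvature. For a line $C=0$, and a constant ratio means that $W$ is a cone about $p$. If $W$ is close to a half-plane of multiplicity one and $\G$ is close to its edge, then in a smaller ball $W$ is a $C^1$ surface with boundary $\G$, and is $C^1$ close to the half-plane \cite{All75}.

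\item[(V3)] Hence small balls of radius $r$ centered on $|W|$ have mass comparable to $r^2$. If $\G_k\to\G$ smoothly and $W_k$ are $\G_k$-stationary with locally bounded masses, a subsequence converges to a $\G$-stationary varifold, and the supports converge locally in Hausdorff distance.
\end{description}

\subsection{Free points}

Call $p\in|W|$ \emph{free} if $p\notin\G$, or if $p$ is an endpoint of an open arc of $\G\setminus|W|$. Say that $W$ is \emph{pinched} at $p$ if some tangent cone at $p$ lies in a solid wedge of angle less than $180^\circ$. The next lemma is close to \cite[\S5]{All75}.

\begin{lem}\label{free}
At a free point, a tangent cone that lies in a half-space through $0$ is a multiple of the boundary plane. In particular $W$ is not pinched there. If $J\subset\G$ is an open arc and $W$ is pinched at every point of $J\cap|W|$, then $J\subset|W|$ or $J\cap|W|=\emptyset$.
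\end{lem}

\begin{proof}
Consider an $\ell$-stationary cone, where $\ell=\R e$. By homogeneity, its first variation has constant densities $F_+,F_-\perp e$ on the two halves of $\ell$. The fields $\zeta(|p|)\,a\times p$ have zero divergence on the cone, so $(F_+-F_-)\cdot(a\times e)=0$ for every $a\in\R^3$. Thus
\begin{equation}\label{torque}
F_+=F_-.
\end{equation}
At a free point of $\G$ one of these vanishes. So at any free point the tangent cones are stationary in all of $\R^3$. A linear function has integral zero over the link of such a cone, which gives the first two assertions. If $J\cap|W|$ were nonempty and not all of $J$, it would contain a free point.
\end{proof}

\section{Regularity near a shallow crease}

\subsection{Models of density at most one}

Let $\ell$ be a line through $0$. A \emph{model} is an $\ell$-stationary varifold $W$ with $0\in|W|$ and $\|W\|(B_r(0))\le\pi r^2$ for all $r$. A \emph{blow-up} of a convergent sequence $W_k$ as in (V3) is a subsequential limit of $(W_k-p_k)/r_k$, where $p_k\in\G_k\cap|W_k|$ converge and $r_k\to0$. If $\lim W_k$ has density at most $1$ at $\lim p_k$, then the blow-up is a model, by (V2).

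A \emph{wedge} is a sum of two half-planes with edge $\ell$, making an angle in $[0^\circ,180^\circ]$. A \emph{truncated $Y$} consists of a strip between $\ell$ and a parallel line, together with two half-planes that meet the strip and each other at $120^\circ$ along the second line.

\begin{prop}\label{models}
Every model is a plane, a half-plane with edge $\ell$, a wedge, or a truncated $Y$.
\end{prop}

\begin{proof}
(a) Suppose that the first variation of $W$ has density at most $1$ along $\ell$, and that some $q\notin\ell$ has density at least $3/2$. We show that $W$ is a truncated $Y$. Let $P$ be the half-plane with edge $\ell$ opposite to $q$. Let $\nu_W,\nu_P$ be the densities of the first variations of $W$ and $P$. For $p\in\ell$,
\[
(p-q)\cdot\nu_W\le\operatorname{dist}(q,\ell)=-(p-q)\cdot\nu_P .
\]
So the boundary term in the monotonicity formula for $W+P$ about $q$ has the good sign. The density ratio starts at no less than $3/2$ and ends at no more than $3/2$. Therefore $\nu_W=-\nu_P$, and $W+P$ is a stationary cone about $q$ of density $3/2$. Its link has length $3\pi$, so it has a singular point, whose density is at least $3/2$. The cone is then translation invariant in that direction, and so it consists of three half-planes at $120^\circ$. Removing $P$ leaves a truncated $Y$.

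(b) Suppose that $W$ is a cone. At points of $\ell\setminus\{0\}$ its tangent cones are sums of half-planes, so the density there is $0$, $1/2$ or $1$. If it is $1$ somewhere, $W$ is also a cone about that point, and is a wedge. Otherwise \eqref{torque} shows that the density is $0$ on both halves of $\ell$ or $1/2$ on both. In the first case $W$ is stationary and is a plane. In the second case (a) and (V1) show that the link is smooth away from $\ell$. Its length is at most $2\pi$, so it is half a great circle.

(c) For a general model, (b) shows that every point of $\ell\cap|W|$ has density $1/2$ or $1$. If one has density $1$, then $W$ is a cone about it and (b) applies. Otherwise, by (V2), $\ell\cap|W|$ is open and closed in $\ell$, and near $\ell$ the varifold is a $C^1$ surface with boundary $\ell$. If it has a singular point, (a) applies. If not, its mod $2$ boundary is $\ell$. A fixed mod $2$ boundary passes to limits of integral varifolds with locally bounded first variation \cite{Whi09}. So a tangent cone at infinity has mod $2$ boundary $\ell$, and by (b) it is a half-plane. By monotonicity $W$ is a half-plane.
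\end{proof}

\subsection{Obtuse wedges}

\begin{lem}\label{wedge}
Suppose $\G_k\to\ell$ smoothly and the $\G_k$-stationary varifolds $W_k$ converge to a wedge of angle strictly between $120^\circ$ and $180^\circ$. For large $k$, $W_k$ consists in $B_1(0)$ of two $C^1$ sheets with boundary $\G_k$. These converge in $C^1$ to the two half-planes.
\end{lem}

\begin{proof}
Straighten $\G_k$ to the $x$-axis by diffeomorphisms that tend smoothly to the identity. The curvature inequalities below are strict, so they survive this change. Write the wedge as $z=-\kappa|y|$, and choose $0<\kappa_1<\kappa<\kappa_2<1/\sqrt3$. On the square $|x-a|,|y|\le\sigma$, with $\sigma$ small, put
\[
b_1=-\kappa_1|y|+(x-a)^2-2y^2,\qquad b_2=-\kappa_2|y|-(x-a)^2+2y^2 .
\]
For $y\ne0$, $b_1$ is a strict supersolution and $b_2$ a strict subsolution of the minimal surface equation. For large $k$ and $|a|\le3$ we have $b_2<z<b_1$ on $|W_k|$ over the boundary of the square.

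A positive maximum of $z-b_1$ on $|W_k|$ would lie off the wire. It is excluded by (V1) if $y\neq0$, and by Lemma \ref{free} if $y=0$. Hence $z\le-\kappa_1|y|$ near the axis, and $W_k$ is pinched at its points on the axis. It has such points, since the limit is not stationary along $\ell$. By Lemma \ref{free}, $|W_k|$ contains the axis for $|x|<3$.

Now suppose that for infinitely many $k$, and some $|a_k|\le2$, the function $z-b_2$ has a negative minimum on $|W_k|$. By (V1) it occurs at a point $(x_k,0,z_k)$, where $z_k<-(x_k-a_k)^2$ and $z_k\to0$. Blow up at $(x_k,0,0)$ with scale $|z_k|$. The resulting model contains $\ell$ and $(0,0,-1)$, and lies in $\{z\ge-1-\kappa_2|y|\}$. But by Proposition \ref{models}, a model containing $\ell$ and $(0,0,-1)$ contains a ray, perpendicular to $\ell$, whose direction is within $60^\circ$ of $(0,0,-1)$. This contradicts $\kappa_2<1/\sqrt3$.

So $|W_k|$ meets $\{y=0\}$ only in the wire. Its two halves are then separately stationary off the wire, and (V2) applies to each.
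\end{proof}

\subsection{Shallow creases}

\begin{thm}\label{shallow}
Let $\G_k\to\G$ be smoothly convergent Jordan curves, and let $W_k\to V$ be $\G_k$-stationary varifolds of bounded mass. Suppose every tangent cone of $V$ is a plane of multiplicity one or a wedge of angle greater than $170^\circ$. Then every blow-up is a plane or a wedge of angle at least $150^\circ$. For large $k$, $W_k$ is a smooth surface of multiplicity one in $\R^3\setminus\G_k$.
\end{thm}

\begin{proof}
Let $p_k\to p$ be the centers of a blow-up, and put $W_{k,r}=(W_k-p_k)/r$. Let $\mathcal G$ be the compact set of planes through $0$ and of wedges of angle at least $150^\circ$ along $T_p\G$. Fix a metric for varifold convergence. If $R_k\to0$ slowly enough, then $\operatorname{dist}(W_{k,R_k},\mathcal G)\to0$.

Suppose that $W_{k,r_k}$ converges to a model at distance $\e_0>0$ from $\mathcal G$. We may take $R_k>r_k$. For any $0<\e<\e_0$, continuity gives $r_k'\in(r_k,R_k)$ with $\operatorname{dist}(W_{k,r_k'},\mathcal G)=\e$. Half-planes, truncated $Y$'s and wedges of angle at most $140^\circ$ stay a positive distance from $\mathcal G$. So if $\e$ is small, a subsequence of $W_{k,r_k'}$ converges to a wedge of angle between $140^\circ$ and $150^\circ$. By Lemma \ref{wedge}, $W_{k,r_k}$ converges to the same wedge. Then $\e_0=\e$, a contradiction.

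Suppose next that $q_k\notin\G_k$ has density at least $3/2$. Let $r_k$ be its distance to $\G_k\cap|W_k|$, so that $W_k$ is stationary in $B_{r_k}(q_k)$. By upper semicontinuity of density, either $V$ or a blow-up has a point of density at least $3/2$. Neither does, and (V1) finishes the proof.
\end{proof}

\section{A bubble held by ribs}

\subsection{Radial graphs}

The \emph{radial graph} of $w:S^2\to\R$ is $\{e^{w(\omega)}\omega\}$. Its area is $\int e^{2w}\sqrt{1+|\nabla w|^2}$. It is minimal where
\[
\M[w]:=a^{ij}(\nabla w)\nabla_{ij}w-2=0,\qquad a^{ij}(\nabla w)=\delta^{ij}-\frac{w_iw_j}{1+|\nabla w|^2},
\]
and it is strictly mean convex where $\M[w]<0$. Its dilates foliate $\R^3\setminus\{0\}$. Their outer unit normal
\[
\xi_w=\frac{\omega-\nabla w}{\sqrt{1+|\nabla w|^2}}
\]
is divergence free where $\M[w]=0$.

Let $\lambda$ be latitude and $\theta$ longitude. Given $N$, the \emph{meridians} are the arcs $\theta\in(2\pi/N)\Z$. A function is \emph{symmetric} if it is invariant under reflection in the equator and in the planes $\theta\in(\pi/N)\Z$. It is \emph{piecewise smooth} if it is continuous, smooth off the meridians and near the poles, and smooth up to each meridian from either side.

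Near a meridian we use Fermi coordinates $(x,y)$. Here $y$ is the signed distance to the meridian, and $x=\lambda-\pi/4$ on it. We describe the northern half of one meridian. The other $2N-1$ halves are always treated in the same way.

\subsection{The bubble}

\begin{prop}\label{bubble}
For large $N$ there is a symmetric, piecewise smooth $u$ with $\M[u]=0$ off the meridians, such that $f(x):=-\p_yu(x,0+)$ has the following properties. It satisfies $0<f<1/100$ for $|\lambda|<\pi/4$, it vanishes for $|\lambda|\ge\pi/4$, and it is comparable to $e^{-1/|x|}$ as $x\uparrow0$.
\end{prop}

\begin{proof}
We begin with a convex surface of revolution that has flat caps. Let
\[
k(\lambda)=c_0\exp\Big(-\frac1{\pi/4-\lambda}-\frac1{\pi/4+\lambda}\Big)\quad\text{for }|\lambda|<\pi/4,
\]
and $k=0$ otherwise, with $c_0$ chosen so that $\int k\cos\lambda\,d\lambda=2$. Put $w(\lambda)=\frac12\int|\sin(\lambda-\mu)|k(\mu)\,d\mu$. Then $w>0$, $w''+w=k$, and $w=|\sin\lambda|$ for $|\lambda|\ge\pi/4$. For $u_0=-\log w$ one computes $\M[u_0]=-Q$, where $Q=0$ for $|\lambda|\geq\pi/4$ and
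\[
Q=\frac{k}{w(1+u_0'^2)}+\frac1{w\cos\lambda}\int_{|\lambda|}^{\pi/4}k(\mu)\sin\mu\,d\mu\quad\text{for }|\lambda|<\pi/4.
\]
Thus $Q$ is smooth and comparable to $k$.

We now move this mean curvature onto the meridians. Let $B$ be $2\pi$-periodic, with $B(\tau)=\tau(\tau-2\pi)/2$ on $[0,2\pi]$. Set
\[
u=u_0+(1+c)N^{-2}Q\cos^2\!\lambda\;B(N\theta)+g,
\]
where $c\in\R$ and $g\in W^{2,4}(S^2)$ has mean zero. Let $F_N(g,c)\in L^4(S^2)$ be $\M[u]$, computed off the meridians. As $N\to\infty$, the maps $F_N$ converge in $C^1$ near $(0,0)$ to
\[
F(g,c)=\M[u_0+g]+(1+c)\,Q\,a^{22}(\nabla(u_0+g)),
\]
where the index $2$ denotes the unit vector along the parallels. We have $F(0,0)=0$ and $DF(0,0)(g,c)=\mathcal L_0g+cQ$, where $\mathcal L_0$ is elliptic with no term of order zero. This map has index zero. It is injective, because $\mathcal L_0g=-cQ$ forces $g$ to be constant by the strong maximum principle.

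So for large $N$, $F_N$ has a unique zero near $(0,0)$, and this zero tends to $(0,0)$. By uniqueness $g$ is symmetric. Since $g\in C^{1,1/2}$, its normal derivative vanishes on the meridians, and regularity for the Neumann problem shows that it is piecewise smooth. Finally $f=(1+c)\pi N^{-1}Q\cos\lambda$.
\end{proof}

Fix such $N$ and $u$. Let $V$ be the radial graph of $u$, and let $m$ be its area. The $N$ arcs of $V$ over the meridians with $|\lambda|\le\pi/4$ are the \emph{ribs}, and their endpoints are the \emph{tips}. Off the ribs, $V$ is a smooth minimal surface. Along each open rib it has a convex crease of angle between $170^\circ$ and $180^\circ$. At the tips it has a tangent plane. We measure height above $V$ by
\[
t(p)=\log|p|-u(p/|p|),
\]
and put $H=\{t<0\}$ and $\xi=\xi_u$.

\subsection{The wires}\label{wires}

Let $x_1=1/10$. Prolong each rib at both ends to a smooth arc in its meridian half-plane, as follows. The arc stays on $V$ for $x\le x_1$. After that $t$ increases strictly, while $x$ is nondecreasing and less than $2x_1$. For $t\ge1$ the arc is radial.

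These $N$ arcs form a trivial tangle in the ball $\{t\le2\}$. Hence any given smooth Jordan curve can be isotoped, inside any open set that meets it, so that it meets a small similar copy of this ball exactly in the corresponding copy of the tangle. Now shrink the tangle toward its center, lengthening the $2N$ radial segments. Then rescale space so that $V$ has its original size. For any large $T$ we obtain a smooth Jordan curve $\G_0$ which consists of our $N$ arcs in $\{t\le T+1\}$, and which in $\{t\ge T-1\}$ is a fixed configuration dilated by $e^T$.

By (V3), a $\G_0$-stationary varifold whose support meets $\{t\ge T\}$ has mass at least $ce^{2T}$. Fix $T$ so that this exceeds $m$. All varifolds below therefore lie in $\{t<T\}$.

\begin{defn}
A smooth function $\psi:\R\to\R$ is \emph{\textbf{admissible}} if it is supported in $[0,x_1]$ and $|\psi(x)|\le\exp(-e^{1/x})$ for $x>0$. The curve $\G_\psi$ is obtained from $\G_0$ by replacing $t=0$ with $t=\psi(x)$ over $0\le x\le x_1$, at each of the $2N$ tips.
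\end{defn}

Every $\G_\psi$ contains the ribs, so $V$ is $\G_\psi$-stationary.

\section{The bubble is the smallest stationary varifold}

\subsection{The unperturbed wire}

\begin{lem}\label{compare}
Let $b$ be piecewise smooth and even in $y$ on an open subset of $S^2$. Suppose $\M[u+b]<0$ up to the meridian and $\p_y(u+b)(x,0+)\le0$. If $W$ is $\G$-stationary, then $t-b$ has no local maximum on $|W|\setminus\G$ over this set.
\end{lem}

\begin{proof}
At such a point $|W|$ touches a dilate of the graph of $u+b$ from the inside. Off the meridian this contradicts (V1). On the meridian put $k(x)=\p_y(u+b)(x,0+)$. If $k<0$ at the point, then $W$ is pinched, contrary to Lemma \ref{free}. If $k=0$ there, then also $k'=0$. In that case $u+b-k(x)|y|$ is a $C^2$ function which lies above $u+b$ and has the same $2$-jet at the point, so (V1) applies again.
\end{proof}

\begin{prop}\label{rigid}
The only nonzero $\G_0$-stationary varifold of mass at most $m$ is $V$.
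\end{prop}

\begin{proof}
Let $W$ be such a varifold. Let $\tau$ be the maximum of $t$ on $|W|$, and let $Z=|W|\cap\{t=\tau\}$. The radial projection of $\G_0\cap\{t<T\}$ consists of $N$ disjoint arcs. Over their complement the leaf $\{t=\tau\}$ is a connected smooth minimal surface. If $Z$ meets this surface, then $Z$ is the whole leaf, by (V1). The creases of the leaf must then lie on the wire, by Lemma \ref{free}. Hence $\tau=0$, and the mass bound gives $W=V$.

Otherwise $Z$ lies over the $N$ arcs. Choose $p\in Z$ with $|\lambda|$ largest, say over $(x_0,0)$. If $p\in\G_0$, the points of the wire just beyond $p$ have $t>\tau$, or have $t=\tau$ and larger $|\lambda|$. So $p$ is free. By Lemma \ref{free}, $x_0\ge0$, and the tangent cones of $W$ at $p$ are multiples of the tangent plane of the leaf.

Let $r=|(x-x_0,y)|$ and $g=x-x_0+r/2$. Consider the sector $\{g>0,\ r<r_0\}$, on which $u$ is smooth. The Hessian of $g$ is nonnegative and has trace $1/(2r)$. So for small $r_0$ and all small $\e>0$,
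\[
\M[u-\e g]\le-c\e/r+C\e<0
\]
on the sector. Over the curved part of its boundary, $t<\tau$ on $|W|$. So for small $\e$ we have $t+\e g\le\tau$ on $|W|$ over the whole boundary. If $r_0$ is small, the points of $|W|$ over the open sector with $t$ near $\tau$ are not on the wire. Lemma \ref{compare} therefore gives $t\le\tau-\e g$ on $|W|$ over the sector. This is incompatible with the tangent cones at $p$.
\end{proof}

\subsection{The perturbed wire}

\begin{thm}\label{least}
If $\psi$ is admissible and close enough to $0$ in $C^\infty$, then the only nonzero $\G_\psi$-stationary varifold of mass at most $m$ is $V$.
\end{thm}

\begin{proof}
Otherwise there are admissible $\psi_k\to0$ and nonzero $\G_{\psi_k}$-stationary $W_k\ne V$ with $A(W_k)\le m$. By (V3) and Proposition \ref{rigid}, $W_k\to V$. We take $k$ large and write $W,\G$ for $W_k,\G_{\psi_k}$. Constants are independent of $k$.

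\medskip\noindent\emph{Step 1: the area identity.}
By Theorem \ref{shallow}, $W$ is a smooth minimal surface of multiplicity one, properly embedded in $\R^3\setminus\G$. Its mod $2$ intersection number with a loop depends only on the class of the loop in $H_1(\R^3\setminus\G)$. This group is generated by a small loop around a distant point of $\G$, which misses $W$. So $W$ is the boundary in $\R^3\setminus\G$ of a bounded open set $I$. Let $\nu$ be its outer normal. The ray through the north pole meets $W$ once, so $I$ agrees with $H$ outside a neighborhood of $V$ that shrinks as $k\to\infty$.

The surface $W$ meets each meridian plane in a set of area zero. Otherwise, by analyticity, it would contain a whole component of the complement of $\G$ in that plane, and every such component that meets $\{t<T\}$ reaches $t=T$.

Define $s\ge0$ by
\[
s^2=\int_W(1-\xi\cdot\nu)=\frac12\int_W|\nu-\xi|^2 .
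\]
The divergence of $\xi$ is the measure $2h\,\Ha$ on the cones over the ribs, where $h=f/\sqrt{1+|\nabla u|^2}\geq0$. The divergence theorem gives
\[
A(W)-m=s^2+\int 2h\,(1_I-1_H)\,d\Ha .
\]
The left side is at most $0$, so $s\to0$. Let $\Lambda(\omega)$ be the length of the set of $t<0$ for which the point with direction $\omega$ and height $t$ is not in $I$. Then
\begin{equation}\label{balance}
s^2\le C\sum_{\text{ribs}}\int f(x)\,\Lambda(x,0)\,dx .
\end{equation}
We shall show that $s>0$ and that the right side is $o(s^2)$.

\medskip\noindent\emph{Step 2: the height in $L^2$.}
Note that $|\nabla_Wt|\le C|\nu-\xi|$. Outside a thin fixed tube around $\G$, $W$ converges smoothly to a connected part of $V$. By Lemma \ref{wedge}, used at a small fixed scale, a uniformly $C^1$ sheet joins this part to the middle of a rib, where $t=0$. Poincar\'e's inequality bounds the integral of $t^2$ outside the tube by $Cs^2$.

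For the inside, let $\pi$ be the nearest point projection to $\G$, and let $\zeta$ be a cutoff equal to $1$ on the tube and supported in the doubled tube. The field $\zeta^2t^2(p-\pi(p))$ vanishes on $\G$, and $\operatorname{div}_W(p-\pi(p))\ge1/2$. The first variation formula gives
\[
\int_W\zeta^2t^2\le C\int_W\big(\zeta^2|t||\nabla_Wt|+|\nabla\zeta|\,t^2\big).
\]
Therefore
\begin{equation}\label{L2}
\int_Wt^2\le Cs^2,\qquad\sup_{|W|}|t|\le C\sqrt s .
\end{equation}
The second bound follows from the first and (V3). In particular $s>0$, since $W\ne V$.

\medskip\noindent\emph{Step 3: upper bounds for the height.}
Put $L=\log(1/s)$ and $R=(2\log L)^{-1}$. By admissibility, $|\psi|\le e^{-L^2}<s^2$ for $x\le R$.

The function $t$ is semiconvex near $V$, since near a meridian it differs from $f(x)|y|=\max(fy,-fy)$ by a $C^{1,1}$ function. Off the meridian planes its level sets are minimal. Hence $\Delta_Wt\ge-C|\nabla_Wt|$ weakly on $W$. Over the $R$-neighborhood of the ribs, $(t-s^2)^+$ vanishes near $\G$. Moser iteration, with the Sobolev inequality of \cite{MS73} and the bound \eqref{L2}, gives
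\begin{equation}\label{crude}
t\le Cs/R\quad\text{on $|W|$ over the $R/2$-neighborhood of the ribs.}
\end{equation}

We improve this near a tip. Let $D_r=\{|(x,y)|\le r\}$. Let $\Delta_0$ be the operator $a^{ij}(\nabla u)\p_{ij}$ with its coefficients frozen at the tip; it has no mixed term. Let $G$ be the Green potential, for $\Delta_0$ on $D_1$, of a nonzero smooth nonnegative density supported in $(-3/4,-1/4)\times\{0\}$. For $0<\e'\ll\e\ll1$ put
\[
\Phi=1-\e G+\e'(1-x^2-y^2).
\]
Then $\Phi\ge0$, $\Phi=1$ on $\p D_1$, and $\Phi\le1-c$ on $D_{1/2}$. Also $\Phi$ is even in $y$ and piecewise smooth, and off the segment it is smooth with $\Delta_0\Phi\le-c$.

Let $\mu(r)$ be the maximum of $(t-s^2)^+$ on $|W|$ over $D_r$. Suppose $8/L\le r\le R/2$ and $\mu(r)>0$, and put $b=s^2+\mu(r)\Phi(x/r,y/r)$. Both $r$ and $\mu(r)/r\le CsL^2$ tend to $0$, so
\[
\M[u+b]\le(-c+o(1))\,\mu(r)/r^2<0 .
\]
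Where $b$ has a crease, $f\ge ce^{-4/r}\ge c\sqrt s$, which exceeds $|\p_yb|$. On the wire, $t\le b$. So Lemma \ref{compare} gives $t\le b$ on $|W|$ over $D_r$, and hence $\mu(r/2)\le(1-c)\mu(r)$. Iterating from \eqref{crude}, we get $\mu(4/L)\le C(LR)^{-2\alpha_0}s/R$ for a fixed $\alpha_0>0$. Thus
\begin{equation}\label{fine}
t\le\eta:=sL^{-\alpha_0}\quad\text{on $|W|$ over }D_{4/L}.
\end{equation}

\medskip\noindent\emph{Step 4: $W$ is attached to most of each rib.}
Put $\rho=L^{-2}$. Define $d$ by $e^{-1/d}=K\eta/\rho$, where $K$ is a large constant. Then $dL\to1$.

Let $-\pi/4\le a\le-d$, and consider the square $|x-a|,|y|\le\rho$. Set $\eta'=\eta$ if $a\ge-3/L$, and let $\eta'$ be the bound in \eqref{crude} otherwise. Over the square, $t\le\eta'$ on $|W|$. We also have $f>5\eta'/\rho$ there. Indeed, in the first case $f\ge ce^{-1/(d-\rho)}\ge c'K\eta/\rho$, and in the second case $f\ge c\sqrt s$. The function
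\[
b=\eta'\Big(\frac{(x-a)^2}{\rho^2}+\frac{5|y|}{\rho}-\frac{4y^2}{\rho^2}\Big)
\]
is nonnegative, and is at least $\eta'$ on the boundary of the square. Since $|\p_yu|$ is small and $\rho,\eta'/\rho\to0$, we have $\M[u+b]<0$. By Lemma \ref{compare}, $t\le b$ on $|W|$ over the square.

The graph of $u+b$ has a strictly convex crease through the point of the rib over $a$. So $W$ is pinched at all its points on the arc $J$ of the rib where $|\lambda|<\pi/4-d$. By Lemma \ref{free} and Step 2, $J\subset|W|$.

We claim that $\Lambda=0$ under $J$. If not, some $q\in|W|$ lies on the open segment from $0$ to a point $p\in J$. By \eqref{L2}, $|p-q|\le C\sqrt s\ll\rho$. Blow up at $p$ with scale $|p-q|$. Since $t\le b$ and $\eta'/\rho\to0$, the limit lies in a half-space whose boundary contains the limit line $\ell$ and is perpendicular to the meridian plane. The limit also contains a point of the meridian plane off $\ell$. No plane through $0$, and no wedge of angle at least $150^\circ$, has both properties. This contradicts Theorem \ref{shallow}.

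\medskip\noindent\emph{Step 5: the rest of each rib.}
The coordinates $(\omega,t)$ are bi-Lipschitz near $V$, and the component of $\nu$ along the leaves is at most $|\nu-\xi|$. So $\Lambda\in BV(S^2)$, and for a square $Q_r$ of side $r\ge\rho$,
\[
|D\Lambda|(Q_r)\le C\int_{W\text{ over }Q_r}|\nu-\xi|\le Crs .
\]
Here we used that the area of $W$ over $Q_r$ is at most $Cr^2$, by \eqref{L2} and (V3). Thus the means of $\Lambda$ over concentric squares $Q_r$ and $Q_{2r}$ differ by at most $Cs$. Also $\int_{S^2}\Lambda\le C\int_W|t|\le Cs$. Hence the mean of $\Lambda$ over $Q_\rho$ is at most $Cs\log L$.

Almost every ray in a meridian plane meets $W$ in a null set, so $\Lambda(x,0)$ is the trace of $\Lambda$. The trace inequality gives $\int\Lambda(x,0)\,dx\le C\rho s\log L$ over each interval of length $\rho$. On $[-d+j\rho,-d+(j+1)\rho]$ we have $f\le Ce^{-1/d}e^{-j/2}$, because $\rho/d^2\to1$. Summing over $j\geq0$ and using Step 4, \eqref{balance} becomes
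\[
s^2\le Ce^{-1/d}\rho s\log L=CK\,s^2L^{-\alpha_0}\log L .
\]
This is false for large $k$.
\end{proof}

\section{Stable films near the bubble}

\subsection{Surfaces attached beyond the tips}

We want minimal graphs that follow the wire past the tips, and whose crease ends before they leave it. The wire will be chosen to fit these graphs, so we may leave the boundary condition unspecified on a short interval.

\begin{lem}\label{solve}
Let $0<\alpha<\beta<x_1$. For every smooth $\psi$ supported in $[0,\alpha]$ and small in $C^2$, there is a symmetric, piecewise smooth $v=v[\psi]$ such that $\M[u+v]=0$ off the meridians and
\[
v(x,0)=\psi(x)\ \text{ for }x\le\alpha,\qquad\p_yv(x,0+)=0\ \text{ for }x\ge\beta .
\]
The map $\psi\mapsto v[\psi]$ can be chosen continuous for the $C^\infty$ topologies, with $v[0]=0$.
\end{lem}

\begin{proof}
Choose a smooth domain $\Omega\subset\{0<\theta<\pi/N\}$, symmetric about the equator and away from the poles, whose boundary contains the arc $x\le x_1$ of the meridian. Let $\chi$ be a smooth function on $\overline\Omega$, even in $\lambda$, that vanishes near the rest of $\p\Omega$. Near that arc, let $\chi=1$ for $x\le\alpha$ and $\chi=0$ for $x\ge\beta$. Let $\mathcal Z$ be the space of smooth functions supported in the union of the open triangle $\{0<\theta<\pi/N,\ \lambda>0\}$ and the interval $(\alpha,\beta)$ of the meridian. We extend all functions symmetrically, and look for
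\[
v=g_1+\chi g_2+\zeta .
\]
Here $g_1\in W^{2,4}(S^2)$ is symmetric, $g_2\in W^{2,4}(\Omega)$ is even in $\lambda$, and $\zeta$ lies in a finite dimensional subspace of $\mathcal Z$. We solve
\begin{equation}\label{system}
\M[u+v]=0,\qquad a^{ij}(\nabla(u+v))\nabla_{ij}g_2=0\ \text{ in }\Omega,\qquad g_2=\psi-g_1\ \text{ on }\p\Omega,
\end{equation}
with $\psi$ extended by zero to the rest of $\p\Omega$. Both boundary conditions for $v$ then hold.

Linearize at zero, and let $\mathcal L$ be the linearization of $\M$ at $u$. The last two equations determine $g_2$ from $g_1$. Then $\mathcal L(\chi g_2)$ involves no second derivatives of $g_2$, so it depends compactly on $g_1$. On symmetric functions $\mathcal L:W^{2,4}\to L^4$ is Fredholm, since it is the operator of a Neumann problem. So $g_1\mapsto\mathcal L(g_1+\chi g_2)$ is Fredholm.

Moreover $\mathcal L\mathcal Z$ is dense in $L^4$ of the triangle. To see this, take a function in $L^{4/3}$ that annihilates it. Extend this function by zero across $(\alpha,\beta)$, and extend the coefficients smoothly. The extension solves the adjoint equation and vanishes on an open set, so it is zero by unique continuation.

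Hence a finite dimensional subspace of $\mathcal Z$ makes the linearization of \eqref{system} surjective, with finite dimensional kernel. The implicit function theorem gives solutions that depend continuously on $\psi$ and vanish when $\psi=0$.

By the second equation, the first expresses $a^{ij}(\nabla(u+v))\nabla_{ij}g_1$ in terms of derivatives of $g_1,g_2$ of order at most one. Apply the Schauder theory alternately to the Neumann problem for $g_1$ and the Dirichlet problem for $g_2$. This gives piecewise smoothness, with bounds on all derivatives. Continuity in $C^\infty$ follows by interpolation.
\end{proof}

\begin{prop}\label{psi}
Every $C^\infty$ neighborhood of $0$ contains an admissible $\psi$ with the following properties. It is positive at points arbitrarily close to $0$. There are numbers $0<\beta_i<\beta_i'<x_1$ and symmetric, piecewise smooth functions $v_i$, tending to $0$ in $W^{1,\infty}$, such that $\M[u+v_i]=0$ off the meridians and
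\[
v_i(x,0)=\psi(x)\ \text{ for }x\le\beta_i',\qquad\p_yv_i(x,0+)=0\ \text{ for }x\ge\beta_i .
\]
\end{prop}

\begin{proof}
Choose numbers $x_1>\gamma_1>\beta_1'>\beta_1>\alpha_1>\gamma_2>\beta_2'>\cdots$ tending to $0$. Let $\sigma_i\ge0$ be a nonzero smooth function supported in $(\gamma_{i+1},\alpha_i)$. Let $v^i[\,\cdot\,]$ be the map of Lemma \ref{solve} for $\alpha_i,\beta_i$. Let $T_i\psi$ be $v^i[\psi](x,0)$ times a cutoff that equals $1$ for $x\le\beta_i'$ and $0$ for $x\ge\gamma_i$. Then $T_i$ is continuous, $T_i0=0$, and $T_i\psi=\psi$ for $x\le\alpha_i$. For $\e_1,\dots,\e_n>0$ put
\[
\psi^n=T_1\big(\e_1\sigma_1+T_2(\e_2\sigma_2+\cdots+T_n(\e_n\sigma_n)\cdots)\big).
\]
The argument of $T_i$ in this formula is $\psi^n1_{\{x\le\alpha_i\}}$. With the earlier parameters fixed, $\psi^n\to\psi^{n-1}$ in $C^\infty$ as $\e_n\to0$, and both functions vanish for $x\le\gamma_{n+1}$.

So we can choose the $\e_n$ one after another, so small that $\psi^n$ converges in $C^\infty$ to an admissible $\psi$ in the given neighborhood. At the same time we can make $\psi1_{\{x\le\alpha_i\}}$ as small as we wish for each $i$. Take $v_i=v^i[\psi1_{\{x\le\alpha_i\}}]$. The identity $v_i(x,0)=\psi(x)$ for $x\le\beta_i'$ holds at every stage $n\ge i$, and passes to the limit. On $(\gamma_{i+1},\alpha_i)$ we have $\psi=\e_i\sigma_i$.
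\end{proof}

\subsection{Stability}

\begin{prop}\label{stable}
Let $S_i$ be the radial graph of $u+v_i$. For large $i$, the set $S_i\setminus\G_\psi$ is a stable soap film bounded by $\G_\psi$.
\end{prop}

\begin{proof}
Drop the index $i$. Let $E$ be the region bounded by $S$, and let $\xi'=\xi_{u+v}$. This field is divergence free off the meridian half-planes. On such a half-plane $\Pi$, its normal component from either side is at most $1/3$ in size, and is zero for $x\ge\beta$.

Let $A\subset\G_\psi$ be the arc of $S\cap\Pi$ with $x\le\beta'$. Choose a thin neighborhood $U$ of its subarc $x\le\beta$, so that $A$ leaves $U$ at two points with $\beta<x<\beta'$. Near these points $\xi'$ is smooth, and we take $\p U$ tangent to $\xi'$ there. Put $D=\Pi\cap U\cap\{x\le\beta\}$. We do this for each meridian, and sum all quantities below over the meridians.

Let $\phi$ be as in the definition of stability, with $\delta$ small compared with $U$. We use rectifiable chains mod $2$. Let $S_\pm$ be the parts of $S$ near $\overline U$ with $\pm y>0$. Put $T=\phi_\#S$ and $T_\pm=\phi_\#S_\pm$. Let $Y_\pm$ be the $3$-chains swept out by $S_\pm$ under the straight homotopy from the identity to $\phi$. We regard them as sets of finite perimeter. The $2$-chain swept out by $A$ lies in $\Pi$, within $\delta$ of the wire, and in $U$ its boundary lies on the wire. By the constancy theorem it vanishes in $U$. Hence, in $U$,
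\[
T=T_++T_-,\qquad T_\pm=S_\pm+\p Y_\pm .
\]

Let $a$ be the total area of the traces on $D$ of $Y_+$ from $y>0$ and of $Y_-$ from $y<0$. Let $b$ be the total area of their traces from the opposite sides. Let $E'$ be the set bounded by $T$, and put
\[
X=U\cap\big((Y_-\cap\{y>0\})\cup(Y_+\cap\{y<0\})\big),\qquad E''=E'\triangle X .
\]
The set $X$ lies within $C\delta$ of $A$. We have four lower bounds.
\begin{enumerate}
\item The divergence theorem for $\xi'$ and $1_{E'}-1_E$ shows that the mass of $T$ off the half-planes is at least $\Ha(S)-(a+b)/3$.
\item In $U\cap\{\pm y>0\}$ we have $E''=E\triangle Y_\pm$, with boundary $T_\pm$. Outside $U$ the boundary of $E''$ is $T$, apart from pieces of $\p U$ through which $\xi'$ has no flux. So, off the half-planes, these parts of $T_\pm$ and $T$ have total mass at least $\Ha(S)-a/3$.
\item In $U\cap\{\pm y>0\}$ we have $\p X=T_\mp$. By projection to $\Pi$, these parts have total mass at least $b$.
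\item On $D$, the chain $T_\pm$ is the difference of the two traces of $Y_\pm$. So $T_+$ and $T_-$ have total mass at least $|a-b|$ there.
\end{enumerate}
All these chains are carried by $\phi(S)$. Since $T=T_++T_-$ mod $2$, almost every point is counted at most twice in the four bounds together. Adding them gives
\[
2\Ha(\phi(S))\ge2\Ha(S)+\tfrac23(b-a)+|a-b|\ge2\Ha(S).\qedhere
\]
\end{proof}

\section{Nonexistence of a least area soap film for a smoothly embedded closed curve in $\R^3$}

\subsection{Peeling the bubble off a rib}

\begin{prop}\label{peel}
If $\psi$ is admissible and is positive at points arbitrarily close to $0$, then $V\setminus\G_\psi$ is not a soap film bounded by $\G_\psi$.
\end{prop}

\begin{proof}
We work in an arbitrarily small neighborhood of a tip, in the bi-Lipschitz coordinates $(x,y,t)$. There $V=\{t=0\}$, and the wire is $\{y=0,\ t=\psi(x)\}$.

We first find a smaller graph that passes under the wire. Take $x_-<0$ near $0$. Let $b_0\le0$ be smooth with small support, and with $b_0(x,0)<0$ exactly for $x_-<x<0$. The first variation of the area of $V$ in the direction $b_0$ is $\int2e^{2u}h\,b_0(x,0)\,dx<0$. So after multiplying $b_0$ by a small constant, the graph $t=b_0$ has area $m-3\Delta$ for some $\Delta>0$.

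Next take $x_+>0$ very small, with $\psi(x_+)>0$. Let $\zeta$ be a product of cutoffs, supported in $|x|,|y|\le x_+$, such that $\zeta(x,0)=1$ wherever $0\le x\le x_+$ and $\psi(x)\le0$. Put $b=b_0-2\zeta\max_{[0,x_+]}|\psi|$. As $x_+\to0$ we have $b\to b_0$ uniformly and in $W^{1,1}$. So we may assume that the graph $t=b$ has area less than $m-2\Delta$. We have $b(x,0)<\psi(x)$ on $(x_-,x_+)$, and $b(x,0)=0$ elsewhere.

We now approximate this graph by a deformation that avoids the wire. The set
\[
D=\{(x,t):x_-<x<x_+,\ b(x,0)<t<\psi(x)\}
\]
is an open topological disk. Choose a smooth closed disk $D'\subset D$ of nearly full area that has an interior point with $t>0$. Projection from that point gives a Lipschitz homotopy $\pi_\tau$ of the $(x,t)$-plane, starting at the identity. It fixes the complement of $D'$, maps $D'$ into itself, and satisfies $\pi_1(D'\cap\{t\le0\})\subset\p D'$.

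Let $\chi_\e(y)$ increase with $|y|$, from $0$ for $|y|\le\e/2$ to $1$ for $|y|\ge\e$. Let $\phi_1$ be a Lipschitz map with small support that changes only $t$, fixes the slab $|y|\le\e/2$, and takes $V$ to the graph $t=\chi_\e b$. Let $\phi_2$ preserve $y$ and act on $(x,t)$ by $\pi_{\tau(y)}$, where $\tau=1$ for $|y|\le\e$ and $\tau=0$ for $|y|\ge2\e$. Given $\delta>0$, the map $\phi=\phi_2\circ\phi_1$ is a $\delta$-deformation if our neighborhood was small enough.

For small $\e$, the surface $\phi_1(V)$ has three parts. The part with $|y|\ge\e$ lies in the graph of $b$ and is fixed by $\phi_2$. The part with $|y|<\e$ and $(x,t)\in D'$ is sent into $\p D'\times[-\e,\e]$, which has area $O(\e)$. The third part is fixed by $\phi_2$. As $\e\to0$, the upper limit of its area is at most a constant times the area of $\{b(x,0)\le t\le0\}\setminus D'$, and hence at most
\[
C\Big(\operatorname{area}(D\setminus D')+\int_0^{x_+}|\psi|\Big).
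\]
This is less than $\Delta$ for suitable $x_+$ and $D'$. Since $\phi$ is injective on the preimage in $V$ of the first and third parts, we obtain
\[
\Ha(\phi(V\cap U_\phi))+\Ha(V\setminus U_\phi)<m
\]
for small $\e$. So $V$ is not $(\mathbf M,0,\delta)$-minimal.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $\G'\subset\R^3$ be a smooth Jordan curve, and let $O$ be an open set that meets it. There are a smooth Jordan curve $\G$, isotopic to $\G'$ and equal to it outside $O$, and a number $m>0$, with the following properties.
\begin{enumerate}
\item Every soap film bounded by $\G$ has area strictly greater than $m$.
\item There are stable soap films bounded by $\G$ whose areas tend to $m$.
\item There is exactly one nonzero $\G$-stationary integral varifold of mass at most $m$. It has mass $m$ and multiplicity one, and it is not a soap film.
\end{enumerate}
\end{thm}

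\begin{proof}
The statement is invariant under similarities. Construct $\G_0$ from $\G'$ as in \S\ref{wires}. Take $\psi$ from Proposition \ref{psi}, small enough for Theorem \ref{least}, and let $\G=\G_\psi$. Theorem \ref{least} and Proposition \ref{peel} give (3). A soap film of area at most $m$ would define the varifold $V$, and so would equal $V\setminus\G$. This gives (1). Proposition \ref{stable} gives (2), since $v_i\to0$ in $W^{1,\infty}$.
\end{proof}

This proves Theorem \ref{rough}.

\begin{remarks}\label{end}\mbox{}
\begin{itemize}
\item For this curve, no class of soap films that contains the stable ones has a member of least area. So the conclusion is unchanged if the deformations in Definition \ref{film} are allowed to reach the wire, to cross it, or to slide the film along it as in \cite{Dav16}. It is also unchanged if unstable films are discarded as unphysical.

\item Some accounts test minimality only in round balls disjoint from the wire, which is a weaker requirement than Almgren's. The deformation in Proposition \ref{peel} is not supported in such a ball, and we make no claim for that variant. Our films touch only part of the wire, so we also do not settle the problem restricted to films that touch all of it.

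\item The construction uses functions that vanish to infinite order. We do not know whether every real analytic Jordan curve, or a generic smooth one, bounds a soap film of least area.
\end{itemize}
\end{remarks}

\end{document}
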